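\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{Thm}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{{\rm i}}
\newcommand{\ee}[1]{{\rm e}^{#1}}
\newcommand{\la}{\lambda}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\begin{document}

\begin{center}
{\Large\bf Form factors of the elliptic Calogero-Sutherland model}\\[4mm]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We compute the form factors of the elliptic Calogero-Sutherland model for every
particle number, every coupling $\la>0$ and every nome $0\le q<1$. The matrix
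elements of the density and of the particle creation operator between any two
eigenstates, and the norms of the eigenstates, are determinants of
one-dimensional integrals. The integrands are built from the solutions of one
ordinary differential equation. This gives the dynamical two-point functions, in
any eigenstate and at any temperature, as convergent sums of ratios of
determinants. For the trigonometric and the hyperbolic potential we express the
determinants by sums and integrals of Gamma functions.
\end{abstract}

\section{Introduction}

This paper is about correlation functions of the elliptic Calogero-Sutherland
(eCS) model. We start from the identity of elliptic functions which Langmann
\cite{L1} derived from a quantum field theory of anyons, and we arrive at
determinant formulas for the matrix elements of the basic local operators. We
first describe the problem and earlier work, and then our results.

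\medskip
\noindent{\bf Background:} The eCS model describes $N$ particles on a circle of
length $2\pi$ with the Hamiltonian
\begin{equation}\label{H}
H_N=-\sum_{j=1}^N\frac{\partial^2}{\partial x_j^2}
+2\la(\la-1)\sum_{j<k}V(x_j-x_k),\qquad V=-(\log\theta)'',
\end{equation}
where $\la>0$, $0\le q<1$ and
\begin{equation}
\theta(r)=2\sin(r/2)\prod_{m=1}^\infty\frac{1-2q^{2m}\cos r+q^{4m}}{(1-q^{2m})^2}.
\end{equation}
Up to a constant, $V$ is the Weierstrass function. For $q=0$ it is Sutherland's
potential $1/(4\sin^2(r/2))$. As $q\to1$ it becomes, after rescaling, the short
range potential $1/(4\sinh^2(r/2))$ \cite{Su}.

To pass from the spectrum of a many-body system to its correlation functions one
needs the norms of the eigenstates and the {\em form factors}, i.e., the matrix
elements of local operators between eigenstates. For the Bose gas with delta
interaction these are the determinants of Gaudin, Korepin and Slavnov
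\cite{Ko,Sl}, on which much of the later theory of that model rests. For $q=0$,
Ha \cite{Ha} and Lesage, Pasquier and Serban \cite{LPS} found the form factors
when one of the two states is the ground state. Their computation uses that the
ground state is a product of pair functions, which in general fails for $q>0$.
For general $N$ and $\la$ we know of no earlier closed formula for form factors at
$q>0$. We also know of none at $q=0$ for two general excited states, which is the
case needed at positive temperature.

Earlier work for $q>0$ concerns eigenvalues and eigenfunctions. The identity of
Ref.~\cite{L1} says that $H_N(x)-H_N(y)$ annihilates $K(x,y)^\la$, with $K$ as in
Eq.~\eqref{K} below. It leads to series for the eigenfunctions \cite{L2}; see
also \cite{KT}. Its analogues for higher and relativistic operators are in
\cite{Ru,HR}, and related integral operators are studied in \cite{Hal,RR}. Baxter
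equations and quantization conditions for the model have been obtained from gauge
theory \cite{NS,HSZ,GN}.

The work closest to ours is that of Kuznetsov, Mangazeev and Sklyanin \cite{KMS}.
For $q=0$ they constructed a $Q$-operator and used it to map Jack polynomials to
products of functions of one variable, and Section~3 carries their construction
over to $q>0$. Such maps had been inverted in special cases, for instance for
Schur polynomials \cite{KS}. We also use an idea from the theory of the Toda chain
and of spin chains \cite{Sm,CGL,GPR}: a Baxter equation and its adjoint produce a
determinant which vanishes for distinct eigenstates.

\medskip
\noindent{\bf Summary of results:} In Section~2 we attach to each eigenstate an
ordinary differential equation of order $N$, which plays the role of the Bethe
equations (Proposition~\ref{P1}). We then state our main Theorem. It gives the
form factors of the density and of the creation operator, and the norms, as
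determinants built from solutions of this equation. All constants are explicit,
nothing is assumed to be small, and bosons, fermions and anyons are treated
together.

Section~3 derives the differential equation from a strengthening of Langmann's
identity. In Section~4 we obtain an integral formula for the eigenfunctions
(Proposition~\ref{P2}), from which the Theorem follows. Section~5 gives the
two-point functions and evaluates the determinants for the trigonometric model
and for the hyperbolic model (Proposition~\ref{P3}). The more technical proofs are
in Appendix~A.

\medskip
\noindent{\bf Notation:} For tuples $x,y$ of any lengths we put
\[
\Sigma x=\sum_jx_j,\quad \Theta(x)=\prod_j\theta(x_j),\quad
\Delta(x)=\prod_{j<k}\theta(x_k-x_j),\quad G(x,y)=\prod_{j,k}\theta(y_k-x_j).
\]
Let $C_n=\{0<x_1<\dots<x_n<2\pi\}$, and write $x\prec y$ if
$y_1<x_1<y_2<\dots<x_n<y_{n+1}$. We write $0^m$ for $m$ zeros and
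$p_x=-\ii\,\partial/\partial x$. In
$\theta(r)=\sum_{\nu\in\Z+1/2}\vartheta_\nu\ee{\ii\nu r}$ the coefficients are
imaginary, odd in $\nu$ and rapidly decreasing. Empty products and determinants
equal $1$. Inner products are antilinear in the first argument. A prime on
$t,N,P,E,k,\varphi,\psi$ labels a second state.

\section{The determinant formula}

\subsection{Eigenstates}

For real $\alpha$ let $\cA_\alpha$ be the space of symmetric real analytic
functions on $\R^N$ which are multiplied by $\ee{2\pi\ii\alpha}$ when one variable
is increased by $2\pi$. We call $\alpha$ the {\em twist}. The operator
\begin{equation}\label{T}
T(u)\varphi(x)=\frac1{\Delta(x)}\prod_{j=1}^N(u-p_{x_j}-\la p_{w_j})\,
\Delta(w)\varphi(x)\Big|_{w=x}
\end{equation}
preserves $\cA_\alpha$, since the numerator vanishes where $x_j-x_k\in2\pi\Z$. It
is a known form of the generating function of the conserved quantities (cf.\
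\cite{Has,GR}):
\begin{equation}\label{D}
\Delta^\la T(u)\Delta^{-\la}=\sum_M\ \prod_{\{j,k\}\in M}(\la-\la^2)V(x_j-x_k)
\prod_{l\text{ unpaired}}(u-p_{x_l}),
\end{equation}
where $M$ runs over the sets of disjoint pairs in $\{1,\dots,N\}$. To check this,
note that $\log\Delta$ is a sum of pair functions with
$p_{x_j}p_{x_k}\log\Delta=-V(x_j-x_k)$. With all derivatives on the right, $T(u)$
is therefore a sum over $M$, with a factor $-\la^2V$ for each pair and
$u-\la(p_{x_l}\log\Delta)-p_{x_l}$ for each unpaired $l$. Conjugating the r.h.s.\ of
\eqref{D} gives the same sum with the pair factor $(\la-\la^2)V-\la V$.

Oshima and Sekiguchi \cite{OS} proved that the operators \eqref{D} commute for
different $u$. We call a monic polynomial $t$ of degree $N$ an {\em eigenvalue} if
$T(u)\varphi=t(u)\varphi$ for all $u$, with a nonzero $\varphi$ in some
$\cA_\alpha$. The eigenvalues with twist $\alpha$ form the set $\cT_N(\alpha)$. The
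total momentum $P$ and the energy $E$ are read off from
\[
t(u)=u^N-Pu^{N-1}+\tfrac12(P^2-E)u^{N-2}+\cdots .
\]

\begin{Lem}\label{L1}
An eigenvalue $t$ has real coefficients and determines $\varphi$ up to a factor,
and $\varphi(0)\ne0$. Let $\varphi_t$ be normalized by $\varphi_t(0)=1$, and put
$\psi_t=\Delta^\la\varphi_t$. Then the $\psi_t$, $t\in\cT_N(\alpha)$, form an
orthogonal basis of $L^2(C_N)$. The span of these $\varphi_t$ is uniformly dense in
the continuous symmetric functions with twist $\alpha$.
\end{Lem}

\noindent{\it (Proof in Appendix~A.1)}

\medskip
This basis fixes the self-adjoint extension of $H_N$. For $\alpha=0$ it is the one
used in \cite{Su,KT}.

\subsection{An ordinary differential equation}

For a polynomial $r$ and an integer $a\ge0$ we define
\begin{equation}\label{L}
L_rg(s)=r(p_s+\la p_w)\theta(w)g(s)\Big|_{w=s},\qquad
\Lambda_ag=\ii^aL_{u^a}g=\sum_{k=0}^a\binom ak\la^k\theta^{(k)}g^{(a-k)} .
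\end{equation}
Let $t=u^N-Pu^{N-1}+\cdots$ be real. The equation $L_tg=0$ has the form
\begin{equation}\label{ode}
\theta g^{(N)}+(N\la\theta'-\ii P\theta)g^{(N-1)}+\cdots=0
\end{equation}
with entire, $2\pi$-antiperiodic coefficients. The points $0$ and $2\pi$ are regular
singular. The $k$-th derivative of \eqref{ode} at $0$ expresses
$(k+N\la)g^{(N-1+k)}(0)$ by lower derivatives. Hence the solutions holomorphic at
$0$ form a space of dimension $N-1$, with a basis $g_{t,b}$ fixed by
\[
g_{t,b}^{(a)}(0)=\delta_{ab},\qquad 0\le a,b\le N-2 .
\]
We continue these functions along $(0,2\pi)$, denote their Wronskian by $W_t$, and
put
\begin{equation}\label{f}
f_t(s)=\theta(s)^{N\la-1}\,\ee{\ii Ps}\,\overline{W_t(s)} .
\end{equation}

\begin{Prop}\label{P1}
A real monic polynomial $t$ is an eigenvalue if and only if all $g_{t,b}$ are
holomorphic at $2\pi$. In this case
\begin{equation}\label{fphi}
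f_t(s)=\theta(s)^{N\la-1}\varphi_t(0^{N-1},s),
\end{equation}
so that the twist is given by
$\ee{2\pi\ii\alpha}=\ee{2\pi\ii P}\,\overline{W_t(2\pi)}$.
\end{Prop}

The proof is in Sections~3.2 and~4.

\subsection{Form factors}

The operator which removes a particle at the origin is $(\Psi\psi)(x)=\psi(0,x)$.
The density $\rho(y)=\sum_j\delta(x_j-y)$ at the origin is $\rho(0)=\Psi^*\Psi$.
Thus
\begin{align*}
\pr{\psi'}{\rho(0)\psi}&=\int_{C_{N-1}}\overline{\psi'(0,x)}\,\psi(0,x)\,dx,\\
\pr{\psi'}{\Psi^*\psi}&=\int_{C_N}\overline{\psi'(0,x)}\,\psi(x)\,dx .
\end{align*}

\begin{Thm}
Let $\la>0$ and $0\le q<1$. For eigenvalues $t,t'$ of degrees $N,N'\ge1$ and with
arbitrary twists, put
\begin{equation}\label{det}
\cD(t',t)=\det_{0\le a,b\le N'-2}
\left[\int_0^{2\pi}\overline{\Lambda_ag_{t',b}(s)}\,f_t(s)\,ds\right],\qquad
Z_N=\prod_{k=1}^N\frac{\Gamma(k\la)^2}{\Gamma(\la)\Gamma(N\la)} .
\end{equation}
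Then
\begin{align}
\pr{\psi_{t'}}{\rho(0)\psi_t}&=Z_N\,\cD(t',t)&&\text{if }N'=N,\label{rho}\\
\pr{\psi_{t'}}{\Psi^*\psi_t}&=Z_N\,\cD(t',t)&&\text{if }N'=N+1,\label{field}\\
\|\psi_t\|^2&=\frac{2\pi}N\,Z_N\,\cD(t,t).\label{norm}
\end{align}
\end{Thm}

\begin{Rem}
The statistics of the field is fixed by the twists of the $N$-particle sectors.
The choices $\alpha=0$, $(N-1)/2$ and $\la(N-1)/2$ give bosons, fermions and anyons
with statistics parameter $\la$.
\end{Rem}

\begin{Rem}
As a check, take $q=0$, $N=3$ and the ground state $\varphi_t=1$, for which
$t=u(u^2-\la^2)$. Then $g_{t,0}=\cos(\la s/2)$, $g_{t,1}=(2/\la)\sin(\la s/2)$ and
$f_t=\theta^{3\la-1}$. One partial integration gives
$\cD(t,t)=\frac23|\int_0^{2\pi}\theta^{3\la}\ee{\ii\la s/2}ds|^2$. Eq.~\eqref{norm}
then yields $(2\pi)^3\Gamma(1+3\la)/(6\Gamma(1+\la)^3)$, which is Dyson's integral.
\end{Rem}

\section{A kernel identity and the Baxter equation}

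In this Section we show that an explicit integral transform maps $\varphi_t$ to a
product of functions $f_t$. Since $H_N$ is invariant under $\la\to\mu:=1-\la$,
Langmann's identity also holds with the exponent $\mu$, and this is the version we
use.

\subsection{The identity}

For $x,y\in\R^N$ let
\begin{equation}\label{K}
K(x,y)=\frac{\Delta(x)\Delta(y)}{G(x,y)},\qquad s=\Sigma y-\Sigma x .
\end{equation}

\begin{Lem}\label{L2}
We have
\begin{equation}\label{R}
R(v):=K^{-1}\prod_j(v-\mu p_{x_j})K=K^{-1}\prod_k(v+\mu p_{y_k})K,
\end{equation}
and
\begin{equation}\label{R0}
\sum_\nu\vartheta_\nu\,\ee{\ii\nu s}R(\mu\nu)=0 .
\end{equation}
\end{Lem}

\begin{proof}
With $\Phi_z(r)=\theta(r+z)/\theta(r)$, Frobenius' determinant formula reads
\[
\det[\Phi_z(y_k-x_j)]=\pm\theta(z)^{N-1}\theta(z+s)K .
\]
Apply $\prod_j(v-\mu p_{x_j})$. With $R$ defined by the first expression in
\eqref{R}, this gives
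\[
\det\bigl[(v\Phi_z-\ii\mu\Phi_z')(y_k-x_j)\bigr]
=\pm\theta(z)^{N-1}K\sum_\nu\vartheta_\nu\ee{\ii\nu(z+s)}R(v+\mu\nu).
\]
Applying $\prod_k(v+\mu p_{y_k})$ instead gives the same l.h.s., and on the right the
second expression for $R$. Comparing Fourier coefficients of the sums in $z$ proves
\eqref{R}. For $v=0$ the l.h.s.\ is $O(z^N)$, because $\Phi_0=1$. Dividing by
$\theta(z)^{N-1}$ and letting $z\to0$ proves \eqref{R0}.
\end{proof}

\subsection{The $Q$-operator}

For $x$ in the alcove $x_1<\dots<x_N<x_{N+1}:=x_1+2\pi$ and real $u$, let
$B_u(x,y)=\ee{-\ii us}|G(x,y)|^{\la-1}$ if $x_j<y_j<x_{j+1}$ for all $j$, and $B_u=0$
otherwise. We define
\[
Q_u\varphi(x)=\frac{\Gamma(N\la)}{\Gamma(\la)^N}\,\Delta(x)^{1-2\la}
\int B_u(x,y)\Delta(y)\varphi(y)\,dy .
\]

\begin{Lem}\label{L3}
Let $\varphi$ be continuous and symmetric with twist $\alpha$. Then $Q_u\varphi$
extends continuously to the closed alcove. For $x\in C_n$ and $m=N-n\ge1$,
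\begin{multline}\label{fuse}
Q_u\varphi(0^m,x)=\frac{\Gamma(N\la)}{\Gamma(m\la)\Gamma(\la)^n}\,
\Theta(x)^{1-(m+1)\la}\Delta(x)^{1-2\la}\\
\times\int_{y\in C_{n+1},\ x\prec y}\ee{-\ii u(\Sigma y-\Sigma x)}
|G(x,y)|^{\la-1}\Theta(y)^{m\la-1}\Delta(y)\,\varphi(0^{m-1},y)\,dy .
\end{multline}
\end{Lem}

\noindent{\it (Proof in Appendix~A.2)}

\medskip
In particular $Q_01$ is bounded, being continuous and translation invariant. For
$\varphi,\varphi'\in\cA_\alpha$ the integral
\[
I_u(\varphi',\varphi)=\int_{C_N}dx\int dy\ \overline{\varphi'(x)}\,
\Delta(x)B_u(x,y)\Delta(y)\,\varphi(y)
\]
therefore converges absolutely, and it is holomorphic in ${\rm Re}\,\la>0$. Its
integrand is invariant under the cyclic shift $\sigma x=(x_2,\dots,x_N,x_1+2\pi)$
applied to both $x$ and $y$. So we may restrict $y$ to $C_N$ instead of $x$.

Let first $\la>2$. For fixed $x$, $B_u$ is then a product of compactly supported
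$C^1$ functions of the single variables $y_k$, and vice versa. We insert \eqref{T}
and integrate by parts once in each variable. This turns
$v-p_{y_k}-\la p_{w_k}$, acting on $\Delta(w)\varphi(y)$, into
$v+p_{y_k}+\mu p_{w_k}$, acting on $\Delta(w)B_u(x,y)$. Since
$B_u=\ee{-\ii us}|G|^{-\mu}$ on its support, Eq.~\eqref{R} gives
\begin{align*}
\prod_k(v+p_{y_k}+\mu p_{w_k})\Delta(w)B_u\Big|_{w=y}&=\Delta(y)R(v-u)B_u,\\
\prod_j(v-p_{x_j}-\mu p_{w_j})\Delta(w)B_u\Big|_{w=x}&=\Delta(x)R(v-u)B_u .
\end{align*}
For real $v$, both $I_u(\varphi',T(v)\varphi)$ and $I_u(T(v)\varphi',\varphi)$ are
thus obtained by inserting the factor $R(v-u)$ into $I_u(\varphi',\varphi)$. Using
also \eqref{R0}, with $\nu$ replaced by $-\nu$, we get
\begin{equation}\label{comm}
I_u(T(v)\varphi',\varphi)=I_u(\varphi',T(v)\varphi),\qquad
\sum_\nu\vartheta_\nu I_{u+\nu}(\varphi',T(u+\la\nu)\varphi)=0 .
\end{equation}
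For fixed $\varphi,\varphi'$ these identities extend to all $\la>0$ by analytic
continuation, as $T$ is a polynomial in $\la$.

Now let $t$ be an eigenvalue. By the first identity in \eqref{comm},
$\Delta^\la Q_u\varphi_t$ is orthogonal to all basis vectors of Lemma~\ref{L1} other
than $\psi_t$. Hence $Q_u\varphi_t=Q_t(u)\varphi_t$, and \eqref{fuse} with $n=0$
gives
\begin{equation}\label{Q}
Q_t(u)=\int_0^{2\pi}\ee{-\ii us}f(s)\,ds,\qquad
f(s):=\theta(s)^{N\la-1}\varphi_t(0^{N-1},s).
\end{equation}
The second identity in \eqref{comm} becomes the Baxter equation
\begin{equation}\label{TQ}
\sum_\nu\vartheta_\nu\,t(u+\la\nu)\,Q_t(u+\nu)=0 .
\end{equation}
Since $L_t\ee{\ii us}=\sum_\nu\vartheta_\nu t(u+\la\nu)\ee{\ii(u+\nu)s}$, Fourier
inversion turns this into
\begin{equation}\label{weak}
\int_0^{2\pi}\overline{L_tg(s)}\,f(s)\,ds=0\qquad
\text{for all }g\in C^\infty[0,2\pi].
\end{equation}
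It is important that no boundary conditions are imposed on $g$.

\begin{proof}[Proof of Proposition~\ref{P1}, necessity and Eq.~\eqref{fphi}]
By \eqref{weak}, $\bar f$ solves the transposed equation on $(0,2\pi)$. Lagrange's
identity gives $\bar fL_tg=\frac d{ds}[g]$, where $[g]$ is a linear differential
expression with leading term $(-\ii)^N\theta\bar fg^{(N-1)}$. On the
$N$-dimensional space of solutions of \eqref{ode}, $g\mapsto[g]$ is a nonzero
linear functional.

Let $g$ be a solution which is holomorphic at one end of the interval. Let $\chi$ be
a cutoff function equal to $1$ near that end and to $0$ near the other. Then
\eqref{weak}, applied to $\chi g$, gives $[g]=0$. The solutions holomorphic at $0$
and those holomorphic at $2\pi$ both form spaces of dimension $N-1$. Both therefore
equal the kernel of the functional.

The Wronskian of $g_{t,0},\dots,g_{t,N-2},g$ is a constant multiple of
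$\theta^{-N\la}\ee{\ii Ps}$, by \eqref{ode}. This constant is a functional of $g$
with the same kernel. Comparing the coefficients of $g^{(N-1)}$ shows that
$\theta\bar f$ is proportional to $\theta^{N\la}\ee{-\ii Ps}W_t$. Both $f$ and $f_t$
behave as $s^{N\la-1}$ at $0$, so $f=f_t$.
\end{proof}

\subsection{Separation of variables}

For $x\in C_n$ consider the arrays $x^1\prec x^2\prec\dots\prec x^n=x$ with
$x^k\in C_k$. Put $s_k=\Sigma x^k-\Sigma x^{k-1}\in(0,2\pi)$, where $\Sigma x^0=0$.
For a bounded Borel function $h$ on $[0,2\pi]^n$ we define
\begin{multline}\label{S}
\cS h(x)=\prod_{k=1}^n\frac{\Gamma(k\la)}{\Gamma(\la)^k}\cdot\Delta(x)^{1-2\la}\\
\times\int h(s_1,\dots,s_n)\prod_{k=1}^{n-1}|G(x^k,x^{k+1})|^{\la-1}
\Delta(x^k)^{2-2\la}\,dx^k .
\end{multline}
This is an elliptic version of the integral of Okounkov and Olshanski \cite{OO}.

\begin{Lem}\label{L4}
Let $t$ be an eigenvalue of degree $N=n+m$, where $m=0$ or $1$. Then
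\begin{equation}\label{sov}
\int_{C_n}\cS h(x)\,\varphi_t(0^m,x)\,\Theta(x)^{(m+1)\la-1}\Delta(x)^{2\la}dx
=Z_N\int_{[0,2\pi]^n}h(s)\prod_{k=1}^nf_t(s_k)\,ds .
\end{equation}
The integral on the left converges absolutely, also if $\varphi_t$ is replaced by
$1$.
\end{Lem}

\begin{proof}
Put $F_k(x)=\Theta(x)^{(N-k+1)\la-1}\varphi_t(0^{N-k},x)$ for $x\in C_k$, so that
$F_0=1$. By \eqref{fuse},
\[
Q_t(u)F_k(x)=\frac{\Gamma(N\la)\,\Delta(x)^{1-2\la}}{\Gamma((N-k)\la)\Gamma(\la)^k}
\int_{x\prec y}\ee{-\ii u(\Sigma y-\Sigma x)}|G(x,y)|^{\la-1}\Delta(y)F_{k+1}(y)\,dy .
\]
We iterate this for $k=0,\dots,n-1$ with independent parameters $u_1,\dots,u_n$. The
boundedness of $Q_01$ gives absolute convergence at each step. The result is
\eqref{sov} for $h=\exp(-\ii\sum u_ks_k)$, with the constant
\[
\prod_{k=1}^n\frac{\Gamma(k\la)\Gamma((N+1-k)\la)}{\Gamma(\la)\Gamma(N\la)}=Z_N .
\]
Both sides of \eqref{sov} are integrals of $h$ against finite measures, and these
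are determined by their Fourier transforms.
\end{proof}

\section{Proof of the determinant formula}

To use \eqref{sov} we must write the second eigenfunction in the form $\cS h$. It
turns out that $h$ can be taken to be a determinant.

\begin{Prop}\label{P2}
Let $t'$ be an eigenvalue of degree $n+1\ge2$, and put
\begin{equation}\label{h}
h_{t'}(s_1,\dots,s_n)=\det_{0\le a,b\le n-1}\bigl[\Lambda_ag_{t',b}(s_{a+1})\bigr].
\end{equation}
Then $\Theta(x)\,\varphi_{t'}(0,x)=\cS h_{t'}(x)$ almost everywhere in $C_n$.
\end{Prop}

\begin{Rem}
Since $\varphi_{t'}$ has a definite total momentum, this recovers the whole
eigenfunction from the solutions of \eqref{ode}. We prove it by testing against
states with the same momentum and particle number. The result does not involve the
test state, so it can afterwards be paired with any other state. This is what
gives the off-diagonal matrix elements.
\end{Rem}

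\begin{Lem}\label{L5}
Fix $N\ge2$ and a real $P$, and let $t$ run over the eigenvalues of degree $N$ with
momentum $P$, for all twists. Then the functions $\psi_t(0,\cdot)$ are orthogonal in
$L^2(C_{N-1})$. Every continuous function with compact support in $C_{N-1}$ is a
uniform limit of linear combinations of the $\varphi_t(0,\cdot)$.
\end{Lem}

\noindent{\it (Proof in Appendix~A.3)}

\begin{proof}[Proof of Proposition~\ref{P2} and of sufficiency in Proposition~\ref{P1}]
Sufficiency is trivial in degree $1$. Let $t'$ be any real monic polynomial of degree
$N=n+1\ge2$ for which the $g_b=g_{t',b}$ are holomorphic at $2\pi$. Then $h=h_{t'}$
and $\cD(t',t)$ are defined.

{\em Step 1: proportionality.} Let $t\ne t'$ be an eigenvalue of degree $N$ with
$P=P'$. Then $L_{t'}-L_t$ is a nontrivial linear combination of
$\Lambda_0,\dots,\Lambda_{n-1}$. By $L_{t'}g_b=0$ and \eqref{weak},
\[
\int_0^{2\pi}\overline{(L_{t'}-L_t)g_b}\,f_t\,ds=0\qquad\text{for all }b .
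\]
The rows in \eqref{det} are thus linearly dependent, and $\cD(t',t)=0$. By
\eqref{sov} with $m=1$, the finite measure
$\overline{\cS h}\,\Theta^{2\la-1}\Delta^{2\la}dx$ annihilates $\varphi_t(0,\cdot)$.

If $t'$ is an eigenvalue, we subtract a multiple of
$\overline{\varphi_{t'}(0,x)}\,\Theta^{2\la}\Delta^{2\la}dx$ so that
$\varphi_{t'}(0,\cdot)$ is annihilated too. Lemma~\ref{L5} now gives
\begin{equation}\label{c}
\cS h=c\,\Theta\,\varphi_{t'}(0,\cdot)\ \text{ if $t'$ is an eigenvalue},\qquad
\cS h=0\ \text{ otherwise}.
\end{equation}

{\em Step 2: an asymptotic determinant.} Take $t=t'$ in the first case, and any
eigenvalue of degree $N$ in the second. Since $\sum s_k=\Sigma x$, Eq.~\eqref{sov}
gives
\begin{equation}\label{xi}
\int_{C_n}\ee{-\xi\Sigma x}\,\overline{\cS h}\,\varphi_t(0,x)\Theta^{2\la-1}\Delta^{2\la}dx
=Z_N\det\left[\int_0^{2\pi}\ee{-\xi s}\,\overline{\Lambda_ag_b}\,f_t\,ds\right].
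\end{equation}
We let $\xi\to+\infty$. The lowest Taylor term of $\theta(w)g_b(s)$ is $ws^b/b!$. With
$d=b+1-a$ we therefore have
\[
\Lambda_ag_b=(d+a\la)s^d/d!+O(s^{d+1})\qquad\text{if }d\ge0,
\]
and $\Lambda_ag_b=O(1)$ otherwise. As $f_t\sim s^{N\la-1}$, the entries in \eqref{xi}
are $\xi^{-N\la-d}(m_{ab}+o(1))$. Here $m_{ab}=(d+a\la)\Gamma(N\la+d)/d!$ for $d\ge0$,
and $m_{ab}=0$ for $d<0$. The binomial series gives
\[
\sum_{b\ge0}m_{ab}z^b=\la\Gamma(N\la)\,(1-z)^{-N\la-1}\bigl(az^{a-1}+(N-a)z^a\bigr).
\]
Multiplication by $(1-z)^{-N\la-1}$ is unitriangular, and the last factor defines a
bidiagonal matrix with diagonal $N,N-1,\dots,2$. So the r.h.s.\ of \eqref{xi} is
asymptotic to $\xi^{-n(N\la+1)}$ times
\begin{equation}\label{const}
Z_N\,(\la\Gamma(N\la))^nN!=\prod_{k=1}^n\frac{\Gamma((k+1)\la+1)\Gamma(k\la)}{\Gamma(\la)} .
\end{equation}
This is not zero. Hence $\cS h\neq0$, and $t'$ is an eigenvalue.

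{\em Step 3: the constant.} Insert \eqref{c} and rescale $x$ by $1/\xi$. By dominated
convergence the l.h.s.\ of \eqref{xi} is asymptotic to $\xi^{-n(N\la+1)}$ times
\[
\bar c\int_{0<x_1<\dots<x_n}\ee{-\Sigma x}\prod_jx_j^{2\la}\prod_{j<k}(x_k-x_j)^{2\la}\,dx .
\]
This is the Laguerre case of Selberg's integral \cite[Sect.~4.7]{Fo}, and its value
is the r.h.s.\ of \eqref{const}. Therefore $c=1$.
\end{proof}

\begin{proof}[Proof of the Theorem]
The case $N'=1$ is trivial. Otherwise take $n=N'-1$ and $h=\overline{h_{t'}}$ in
\eqref{sov}. Each row of \eqref{h} depends on one variable only, so the r.h.s.\ is
$Z_N\cD(t',t)$. By Proposition~\ref{P2} the l.h.s.\ is
\[
\int_{C_n}\overline{\varphi_{t'}(0,x)}\,\varphi_t(0^m,x)\,
\Theta(x)^{(m+1)\la}\Delta(x)^{2\la}dx .
\]
Since $\Delta(0,x)=\Theta(x)\Delta(x)$, the cases $m=1$ and $m=0$ are \eqref{rho} and
\eqref{field}. Eq.~\eqref{norm} follows from \eqref{rho}, because in an eigenstate the
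density has the constant mean $N/2\pi$.
\end{proof}

\section{Correlation functions}

\subsection{Two-point functions}

Let $\rho_d=\sum_j\ee{\ii dx_j}$ for $d\in\Z$. For states of equal twist,
$\pr{\psi_{t'}}{\rho(y)\psi_t}$ depends on $y$ through $\ee{\ii(P-P')y}$. The Theorem
and Lemma~\ref{L1} therefore give the $L^2$ expansion
\begin{equation}\label{MN}
\rho_d\,\psi_t=N\sum_{t'}\frac{\cD(t',t)}{\cD(t',t')}\,\psi_{t'},
\end{equation}
where $t'$ runs over the eigenvalues with the degree and twist of $t$ and with
$P'=P+d$. By \eqref{rho}, $\overline{\cD(t',t)}=\cD(t,t')$. In the normalized state
$t$ the density correlation function at time $\tau$ is thus
\begin{equation}\label{corr}
\bigl\langle\rho_d(\tau)^*\rho_d(0)\bigr\rangle_t
=N^2\sum_{t'}\ee{-\ii(E'-E)\tau}\,
\frac{\cD(t',t)\,\cD(t,t')}{\cD(t,t)\,\cD(t',t')} .
\end{equation}
These weights do not change if we rescale $f_t$ and $f_{t'}$, or replace the
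$g_{t,b}$ and $g_{t',b}$ by other bases of their spans.

In the same way, the Green's function in a state $t'$ of degree $N+1$ is
\begin{equation}\label{green}
\bigl\langle\Psi(y,\tau)^*\Psi(0,0)\bigr\rangle_{t'}
=\frac{N(N+1)Z_N}{(2\pi)^2Z_{N+1}}\sum_{t\in\cT_N(\alpha)}
\frac{\ee{\ii(E'-E)\tau-\ii(P'-P)y}\,|\cD(t',t)|^2}{\cD(t,t)\,\cD(t',t')},
\end{equation}
with $\alpha$ fixed by the statistics. By Parseval's identity the weights in
\eqref{corr} and \eqref{green} are nonnegative, with sums at most $N^2$ and equal to
$(N+1)/2\pi$, respectively. So both series converge absolutely. They can be averaged
with Gibbs weights to give the correlation functions at any temperature.

\subsection{The trigonometric case}

For $q=0$ the $\varphi_t$ are normalized Jack polynomials times
$\ee{\ii\alpha\Sigma x}$, and
\[
t(u)=\prod_j(u-k_j),\qquad k_j=\kappa_j+\alpha+\tfrac\la2(N+1-2j),
\]
with integers $\kappa_1\ge\dots\ge\kappa_N$. Only $\vartheta_{\pm1/2}=\mp\ii$ are
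nonzero. For $b=1,\dots,N-1$ let $U_b$ be the set of points from $k_{b+1}+\la/2$ to
$k_b-\la/2$ in steps of one. Define $c_t$ on $U_b$ by $c_t=1$ at the left end and
\[
c_t(u+1)=c_t(u)\,\frac{t(u+\la/2)}{t(u+1-\la/2)} .
\]
Direct substitution shows that $\sum_{u\in U_b}c_t(u)\ee{\ii us}$ solves
\eqref{ode}. The sets $U_b$ are disjoint, so these $N-1$ functions form a basis of
the holomorphic solutions. Moreover,
\[
Q_t(u)=2\Gamma(N\la)\,\ee{-\ii\pi(u-\alpha)}\cos\pi\bigl(u-\alpha-\tfrac{N\la}2\bigr)
\prod_j\frac{\Gamma(u-k_j+\frac{1-\la}2)}{\Gamma(u-k_j+\frac{1+\la}2)} .
\]
Indeed, by \eqref{TQ} the quotient of $Q_t$ by the last product has period $1$. It
is identified as $u\to+\infty$ from the contributions of the two endpoints in
\eqref{Q}, where $f_t$ behaves as $s^{N\la-1}$ and as
$\ee{2\pi\ii\alpha}(2\pi-s)^{N\la-1}$.

In \eqref{MN} and \eqref{corr} we may therefore replace $\cD(t',t)$ by
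\[
\det_{a,b}\Bigl[\sum_{u\in U_b'}c_{t'}(u)\Bigl((u+\tfrac\la2)^aQ_t(u+\tfrac12)
-(u-\tfrac\la2)^aQ_t(u-\tfrac12)\Bigr)\Bigr],
\]
where the $U_b'$ belong to $t'$. The entries are terminating hypergeometric sums.
Eq.~\eqref{MN} is then a closed Murnaghan-Nakayama rule for Jack polynomials.

\subsection{The hyperbolic case}

We rescale the circle to length $\ell$ and put $q=\ee{-2\pi^2/\ell}$, so that
$V(r)\to1/(4\sinh^2(r/2))$ as $\ell\to\infty$. For distinct real $k_1,\dots,k_N$ write
$k_{jl}=k_j-k_l$, and define for $b=1,\dots,N-1$
\begin{equation}\label{gam}
\gamma_{k,b}(s)=\int_\R\ee{\ii us+\pi(2b-N)u}
\prod_j\Gamma\bigl(\tfrac\la2+\ii(u-k_j)\bigr)\Gamma\bigl(\tfrac\la2-\ii(u-k_j)\bigr)\,du .
\end{equation}
Let $W_k$ be the Wronskian of these functions, and put
\begin{align*}
f_k(s)&=|2\sinh(s/2)|^{N\la-1}\,\ee{\ii s\Sigma k}\,\overline{W_k(s)},\\
A_j&=2\pi\Gamma(\la)\prod_{l\ne j}\Gamma(\ii k_{jl})\Gamma(\la-\ii k_{jl}),\\
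\cN(k)&=\prod_j|A_j|^{N-1}\prod_{j<l}(2k_{jl}\sinh\pi k_{jl})^{N-2}.
\end{align*}
With $\theta(s)=2\sinh(s/2)$ in $\Lambda_a$, $a=0,\dots,N-2$, let
\[
\cJ(k',k)=\det_{a,b}\left[\lim_{\varepsilon\downarrow0}\int_\R\sgn(s)\,
\ee{\ii\pi\la(b-N/2)\sgn(s)-\varepsilon|s|}\,
\overline{\Lambda_a\gamma_{k',b}(s)}\,f_k(s)\,ds\right].
\]

\begin{Prop}\label{P3}
Let $N\ge2$ and let $k_1,\dots,k_N,k_1',\dots,k_N'$ be distinct real numbers. For large
$\ell$ there are eigenvalues $t,t'$ with any prescribed common twist which tend to
$\prod(u-k_j)$ and $\prod(u-k_j')$. For all such families,
\[
\lim_{\ell\to\infty}\ \ell^{2N}\,
\frac{|\pr{\psi_{t'}}{\rho(0)\psi_t}|^2}{\|\psi_{t'}\|^2\|\psi_t\|^2}
=\frac{|\cJ(k',k)\,\cJ(k,k')|}{\cN(k)\,\cN(k')} .
\]
\end{Prop}

\noindent{\it (Proof in Appendix~A.4)}

\section{Conclusion}

The Theorem reduces the many-dimensional integrals which define the norms and form
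factors of the eCS model to determinants of single integrals. For $q>0$ the
eigenvalues entering them are fixed implicitly by Proposition~\ref{P1}, as the Bethe
roots are in Slavnov's formula. All our results are for finite $N$. We have not
evaluated the sums \eqref{corr} and \eqref{green} in the thermodynamic limit. That
requires the asymptotics of $\cD(t',t)$ for large $N$, which remains open.

\section*{Appendix~A: Proofs}

A subscript $0$ on $\theta$, $\Delta$ or $G$ means $q=0$.

\subsection*{A.1 Proof of Lemma~\ref{L1}}

Multiplication by $\ee{\ii\alpha\Sigma x}$ maps $\cA_0$ to $\cA_\alpha$ and $t(u)$ to
$t(u-\alpha)$, so in constructing the basis we take $\alpha=0$. We use the following
facts about the Jack polynomials $P_\kappa(\ee{\ii x})$, where
$\kappa_1\ge\dots\ge\kappa_N$ are integers \cite[Ch.~VI]{Mac}, \cite[Sect.~2]{KMS}.
They form an orthogonal basis for the weight $\Delta_0^{2\la}$ on $C_N$. Those with
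$\max|\kappa_j|\le k$ span the symmetric trigonometric polynomials of degree at most
$k$ in each variable. They do not vanish at $x=0$. For $q=0$ they are eigenfunctions
of $T(u)$, which is then Sekiguchi's operator, with the eigenvalues given in
Section~5.2.

{\em The basis.} As in \cite{KT} we write $\psi=\Delta_0^\la\chi$. On $\chi$ the
Hamiltonian acts as $H=H^0+U$. Here $H^0$ is diagonal in the Jack basis, and $U$ is a
real, symmetric, periodic and analytic function. Let $\Pi_k$ project onto the span of
the $P_\kappa$ with $\max|\kappa_j|=k$. On its range $1+H^0$ is comparable to
$(1+k)^2$, so $H$ is self-adjoint with compact resolvent.

By Bernstein's inequality, the modulus of a trigonometric polynomial of degree $k$
exceeds half its maximum on a cube with side of order $1/k$. The weight of such a cube
is bounded below by a power of $1/k$. Hence
\begin{equation}\label{nik}
\sup|\Pi_k\chi|\le C(1+k)^C\|\Pi_k\chi\| .
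\end{equation}
Write $U=\sum_mU_m$ with real symmetric trigonometric polynomials $U_m$ of degree at
most $m$ and $\sup|U_m|=O(\ee{-2bm})$, $b>0$. Then $\Pi_kU_m\Pi_l=0$ for $|k-l|>m$.
So $U$ is bounded in each norm $\|\chi\|_r=\|\sum_k(1+k)^r\Pi_k\chi\|$. For
$\Omega=\sum_k\ee{b\min(k,k_0)}\Pi_k$ we likewise get $\|\Omega U\Omega^{-1}\|\le c$,
with $c>0$ independent of $k_0$.

If $H\chi=E\chi$, then $\|(H^0-E)\Omega\chi\|\le c\|\Omega\chi\|$. Let $\Pi$ be the
spectral projection of $H^0$ for $[E-2c,E+2c]$. It follows that
$\|\Omega\chi\|\le2\|\Omega\Pi\chi\|$, which stays bounded as $k_0\to\infty$ since $\Pi$
has finite rank. So $\|\Pi_k\chi\|=O(\ee{-bk})$, and by \eqref{nik} $\chi$ is analytic.
Thus $\varphi=(\Delta_0/\Delta)^\la\chi$ lies in $\cA_0$.

For real $u$, $T(u)$ is symmetric on $\cA_0$ with respect to the weight
$\Delta^{2\la}$. For large $\la$ this follows from \eqref{D} by partial integration on
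the torus, and for all $\la>0$ by analytic continuation. The commuting operators $T(u)$
therefore preserve the finite-dimensional eigenspaces of $H$ and can be diagonalized
there, with real eigenvalues.

{\em Density.} A symmetric trigonometric polynomial lies in the domain of every power of
$H$. By the estimate $\|\chi\|_{r+2}\le C_r(\|H\chi\|_r+\|\chi\|_r)$, its eigenfunction
expansion converges in every norm $\|\cdot\|_r$. By \eqref{nik} it converges uniformly.
Since these polynomials are uniformly dense, the density statement follows.

{\em Uniqueness.} Write $T(u)=\sum_k(-1)^ku^{N-k}T_k$. On symmetric analytic germs at
$0$, $T_k$ lowers the order of vanishing by at most $k$, and the part which lowers it by
exactly $k$ does not depend on $q$. To a symmetric polynomial $F=r(e_1,\dots,e_N)$,
written in terms of the elementary ones, attach the functional
\[
\ell_F(\varphi)=(r(T_1,\dots,T_N)\varphi)(0).
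\]
If $F$ has degree at most $d$, this depends only on the Taylor polynomial of $\varphi$
of degree $d$. On symmetric polynomials of degree at most $d$, the pairing
$\ell_F(\varphi)$ is block triangular with diagonal blocks independent of $q$.

For $q=0$ the pairing is nondegenerate. Indeed, if $\ell_F=0$, evaluation on $P_\kappa$
gives $F(k_1,\dots,k_N)=0$ for all $\kappa$, and so $F=0$. The pairing is therefore
nondegenerate for all $q$. For an eigenfunction, $\ell_F(\varphi)$ is $\varphi(0)$ times
a number determined by $t$. So $t$ and $\varphi(0)$ determine the Taylor series of
$\varphi$, whatever its twist, and $\varphi(0)=0$ forces $\varphi=0$. \qed

\subsection*{A.2 Proof of Lemma~\ref{L3}}

We use the change of variables of \cite[Sect.~3]{KMS}. Partial fractions give
\begin{equation}\label{pf}
\prod_k\frac{\theta_0(y_k-z)}{\theta_0(x_k-z)}
=\cos\frac s2+\sin\frac s2\sum_j\eta_j\cot\frac{x_j-z}2,\qquad \sum_j\eta_j=1,
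\end{equation}
where
\[
r_j:=\theta_0(s)\eta_j=\frac{\prod_k\theta_0(y_k-x_j)}{\prod_{k\ne j}\theta_0(x_k-x_j)} .
\]
The $\eta_j$ are positive if $x_j<y_j<x_{j+1}$ for all $j$. Conversely, for positive
$\eta_j$ and $0<s<2\pi$ the r.h.s.\ of \eqref{pf} has one zero in each of these
intervals. So $y\mapsto(s,\eta)$ is a bijection onto the product of $(0,2\pi)$ and the
open simplex.

By Frobenius' formula with $q=0$ and $z=\pi$,
$|\det\partial r/\partial y|=|\cos(s/2)|\Delta_0(y)/\Delta_0(x)$. This gives
\begin{equation}\label{jac}
\Delta_0(y)\,dy=\Delta_0(x)\,\theta_0(s)^{N-1}ds\,d\eta .
\end{equation}
As $\prod_jr_j=|G_0(x,y)|/\Delta_0(x)^2$, we obtain
\[
Q_u\varphi(x)=\int_0^{2\pi}\ee{-\ii us}\theta_0(s)^{N\la-1}\,
\mathbb E\bigl[J(x,y)\varphi(y)\bigr]\,ds .
\]
Here $\mathbb E$ is the average over $\eta$ in the Dirichlet distribution with
parameters $(\la,\dots,\la)$, and $J$ is the ratio of
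$\Delta(x)^{1-2\la}|G|^{\la-1}\Delta(y)$ to its value at $q=0$. It is a product of
powers of the positive, even, periodic function $\theta/\theta_0$.

For given $x$ and $s$, the integrand depends only on the multiset of the $y_k$ modulo
$2\pi$. These are the zeros of the r.h.s.\ of \eqref{pf} multiplied by
$\prod_k\theta_0(x_k-z)$, so they vary continuously with $x$ in the closed alcove.
Dominated convergence gives the continuity of $Q_u\varphi$.

At the point $(0^m,x)$, $m-1$ of the zeros are at $0$. The others, which we now call
$y\in C_{n+1}$, are given by \eqref{pf} for the $n+1$ points $(0,x)$, with the first $m$
weights replaced by their sum $\eta_0$. The new weights have the Dirichlet distribution
with parameters $(m\la,\la,\dots,\la)$. By \eqref{jac} for $n+1$ points, the measure of
integration becomes
\[
\frac{\Gamma(N\la)}{\Gamma(m\la)\Gamma(\la)^n}\,r_0^{m\la-1}\prod_{j=1}^nr_j^{\la-1}\,
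\frac{\Delta_0(y)}{\Delta_0(0,x)}\,dy .
\]
Inserting the $r_j$ gives the kernel in \eqref{fuse} with $\theta_0$ in place of
$\theta$. In $J$, the ratio $\theta/\theta_0$ occurs at $x_j$ with the exponent
$m(1-2\la)+(m-1)(\la-1)=1-(m+1)\la$, and at $y_k$ with the exponent
$(m-1)+m(\la-1)=m\la-1$. So $J$ turns every $\theta_0$ into $\theta$. \qed

\subsection*{A.3 Proof of Lemma~\ref{L5}}

If $P=P'$, then $\overline{\psi_{t'}}\psi_t$ is a function of the $N$ gaps $x_{j+1}-x_j$,
and the inner product in question is its integral over the simplex of gaps. The shift
$\sigma$ permutes the gaps and multiplies the function by
$\ee{2\pi\ii(\alpha-\alpha')}$, where $\alpha,\alpha'$ are the two twists. So the
integral vanishes if the twists differ modulo $1$. If they agree, it equals
$(N/2\pi)\pr{\psi_{t'}}{\psi_t}$, and Lemma~\ref{L1} applies.

Given a continuous $F$ with compact support in $C_{N-1}$, put
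$\chi(x)=\ee{\ii Px_1}F(x_2-x_1,\dots,x_N-x_1)$ on the alcove. The shift $\sigma^N$ acts
on $\chi$ as the scalar $\ee{2\pi\ii P}$. Hence $\chi$ is a sum of $N$ functions of
momentum $P$, on each of which $\sigma$ acts as a scalar $\ee{2\pi\ii\alpha}$ with
$N\alpha\in P+\Z$. Each of them extends to a continuous symmetric function with twist
$\alpha$. By Lemma~\ref{L1} it is a uniform limit of combinations of eigenfunctions,
whose momenta lie in $P+\Z$. Averaging over translations by $a\in[0,2\pi]$ with the
weight $\ee{-\ii Pa}$ removes those with momentum different from $P$. \qed

\subsection*{A.4 Proof of Proposition~\ref{P3}}

By scaling, Section~2 holds with $\ell$ in place of $2\pi$. The quantity to be computed
is $N^2\ell^{2N-2}$ times the ratio of determinants in \eqref{corr}, so we are free to
choose bases and normalizations.

{\em Step 1: removing the Gaussian.} Jacobi's imaginary transformation gives
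$\theta(s)=\ee{-s^2/2\ell}\hat\theta(s)$ with
\[
\hat\theta(s)=2\sinh(s/2)\prod_{m\ge1}
\frac{(1-\ee{s-m\ell})(1-\ee{-s-m\ell})}{(1-\ee{-m\ell})^2} .
\]
Put $g=\ee{\la s^2/2\ell}\hat g$. Since $L_rg=r(p_z)\theta(s+\la z)g(s+z)|_{z=0}$, we find
\[
L_rg=\ee{-\mu s^2/2\ell}\hat L_{\hat r}\hat g,\qquad
\hat r=\exp(-\la\mu\,\partial_u^2/2\ell)\,r,
\]
where $\hat L$ is formed with $\hat\theta$. Likewise $f=\ee{\mu s^2/2\ell}\hat f$. The
Gaussians cancel in \eqref{det}. After a unitriangular row operation, $\cD$ is given by
the same formula with hats.

{\em Step 2: asymptotics of solutions.} Let $t$ be any real family tending to
$\prod(u-k_j)$. For large $\ell$ the roots $\hat k_j$ of $\hat t$ are real, and they tend
to $k_j$. The functions \eqref{gam} are holomorphic near $\R$ and solve the limiting
equation. To see the latter, shift the contour by $\pm\ii/2$ in the terms coming from
$\ee{\pm w/2}$. The factors $t(u\mp\ii\la/2)$ cancel the only poles that could be
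crossed, and the two integrands then agree by $\Gamma(z+1)=z\Gamma(z)$. Let $\hat g_b$ be
the solution holomorphic at $0$ with the same first $N-1$ Taylor coefficients as
$\gamma_{k,b}$. Then $\hat g_b\to\gamma_{k,b}$ locally uniformly near $\R$.

Put $\epsilon(s)=\ee{-|s|}+\ee{|s|-\ell}$. For $1\le\pm s\le\ell-1$, $\hat\theta$ and its
derivatives agree with those of $\pm\ee{\pm s/2}$ up to a relative error $O(\epsilon)$.
So $y_b=\ee{\la|s|/2}\hat g_b$ solves $\hat t(p_s)y=0$ up to lower order terms with
coefficients $O(\epsilon)$. Define an $N\times(N-1)$ matrix $c(s)$ by
\[
y_b^{(a)}(s)=\sum_j(\ii\hat k_j)^a\,\ee{\ii\hat k_js}c_{jb}(s),\qquad 0\le a<N .
\]
Then $|dc/ds|\le C\epsilon|c|$. Hence $c(s)=c^\pm+O(\epsilon(s))$ uniformly in $\ell$,
where $c^\pm=c(\pm\ell/2)$. The limits of $c^\pm$ are therefore the coefficients of
$\gamma_{k,b}$ at $\pm\infty$, which come from the poles $u=k_j\pm\ii\la/2$ in
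\eqref{gam}:
\begin{equation}\label{cpm}
c^+\to AX\Omega,\qquad c^-\to\bar AX\Omega^{-1}.
\end{equation}
Here $A={\rm diag}(A_j)$, $X_{jb}=\ee{\pi(2b-N)k_j}$ and
$\Omega={\rm diag}(\Omega_b)$ with $\Omega_b=\ee{\ii\pi\la(b-N/2)}$. All maximal minors of
$X$ are nonzero, so the $\hat g_b$ form a basis for large $\ell$.

{\em Step 3: matching.} The function $y$ attached to $g$, taken at $s\in(0,\ell)$, equals
the one attached to $g(\ell+\cdot)$, taken at $s-\ell$. By Proposition~\ref{P1}, $t$ is
thus an eigenvalue if and only if
\begin{equation}\label{match}
{\rm diag}(\ee{\ii\hat k_j\ell})\,c^+=c^-M
\end{equation}
for some matrix $M$, and then $g_b(\ell+s)=\sum_ag_a(s)M_{ab}$.

The symmetry $g(s)\mapsto\overline{g(-s)}$ shows that the column spaces of $c^+$ and
$c^-$ are complex conjugate. Let $m_j$ be the minor of $c^+$ without row $j$. Then
\eqref{match} holds if $\ee{\ii\hat k_j\ell}=m_j/\bar m_j$ for all $j$. On a cube of side
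$\ell^{-1/2}$ around $k$, the $m_j$ are continuous in $\hat k$ and converge uniformly to
nonzero constants. For suitable integers $n_j$, Brouwer's theorem therefore solves
$\hat k_j=(2\pi n_j+2\arg m_j)/\ell$ in this cube. A shift of $u$ by $O(1/\ell)$ adjusts
the twist. This proves the existence statement.

For any family of eigenvalues, pass to a subsequence along which all
$\ee{\ii\hat k_j\ell}$ converge. By \eqref{cpm} and \eqref{match}, the limit of
${\rm diag}(\ee{\ii\hat k_j\ell}A_j/\bar A_j)$ preserves the column space of $X$. This is a
hyperplane whose normal has no zero entry, so the limit is a scalar $\omega$, and
$M\to\omega\Omega^2$. Since $\prod_jA_j$ is real, $\ee{\ii P\ell}\to\omega^N$. By
\eqref{f} and \eqref{fphi}, the twist factor is $\ee{\ii P\ell}\,\overline{\det M}$, which
tends to $\omega$. Hence $\omega$ is the same for $t$ and $t'$.

{\em Step 4: the integrals.} Let $v_j=\det[(\ii k_l)^a]_{l\ne j,\ 0\le a\le N-2}$. On
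$[1,\ell-1]$, Step~2 and the Cauchy-Binet formula give
\begin{align*}
\ee{-\mu s/2}\hat\Lambda_a\hat g_b&=\sum_j(\ii\hat k_j)^ac^+_{jb}\,\ee{\ii\hat k_js}+O(\epsilon),\\
\ee{\mu s/2}\hat f&=\sum_j\beta_j\,\ee{\ii\hat k_js}+O(\epsilon),
\qquad \beta_j=\overline{v_jm_j}+o(1).
\end{align*}
So each integrand in $\cD$ is a sum of exponentials plus $O(\epsilon)$.

For $\cD(t,t)$ the entries are
$\ell\sum_j\overline{(\ii k_j)^ac^+_{jb}v_jm_j}+o(\ell)$. Applying Cauchy-Binet again, and
Vandermonde's formula to \eqref{cpm}, we get
\[
|\cD(t,t)|\sim N\ell^{N-1}\prod_j|v_jm_j|\sim N\ell^{N-1}\cN(k).
\]

For $\cD(t',t)$ all frequencies $\hat k_j-\hat k_l'$ stay away from zero. At the point
$s$ the integrand tends to $\overline{\Lambda_a\gamma_{k',b}}\,f_k$. At the point
$\ell+s$, $s<0$, it tends to $-\Omega_b^{-2}$ times the same function, by Step~3 and the
antiperiodicity of $\theta$. We integrate the remainder by dominated convergence and the
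exponentials exactly. The two boundary terms of each exponential are its
$\varepsilon$-regularized integrals over the two half lines. Since $\prod_b\Omega_b=1$,
we obtain $\cD(t',t)\to\cJ(k',k)$. This limit does not depend on the subsequence, and the
Proposition follows. \qed

\end{document}
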